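\documentclass[11pt,letterpaper]{amsart}
\usepackage{mathtools,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\g}{\mathfrak g}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[DTMP in the full Type I regime]{Dry Ten Martini Problem in the Full Type I Regime}
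\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that an analytic one-frequency $\SL(2,\R)$ cocycle which is
homotopic to a constant, has acceleration one and has resonant rotation
number lies at the edge of an interval of uniform hyperbolicity. The
frequency is any irrational number, and the Lyapunov exponent may vanish.
In particular, labelled gaps are open at critical Type I energies. Together
with the known subcritical case, this completes the proof of the conjecture
of Ge--Jitomirskaya--You. It follows that every small analytic perturbation
of the critical almost Mathieu operator has all its gaps open.
\end{abstract}
\maketitle

\section{Introduction}
Let $\alpha\in\R\setminus\Q$ and $v\in C^\omega(\T,\R)$. The operators
\[
(H_{v,\alpha,x}u)_n=u_{n+1}+u_{n-1}+v(x+n\alpha)u_n,\qquad x\in\T,
\]
share a spectrum $\Sigma_{v,\alpha}$ and an integrated density of states
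$N_{v,\alpha}$. On any gap, $N_{v,\alpha}\equiv k\alpha\pmod\Z$ for an
integer $k$ \cite{JM}. The Dry Ten Martini Problem (DTMP) asks whether every
label $k$ occurs. For the almost Mathieu potential $2\lambda\cos2\pi x$ the
answer is positive. After \cite{CEY,P,AJ}, the case $|\lambda|\neq0,1$ was
settled by Avila--You--Zhou \cite{AYZ}. The case $|\lambda|=1$ was settled
very recently by Borgnia--Faust \cite{BF} and Avila--You--Zhou \cite{AYZc}.

General potentials are classified through the cocycle
\[
S_E^v(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix}.
\]
For an analytic cocycle $A$ over $x\mapsto x+\alpha$, let $L_y(A)$ be the
Lyapunov exponent of $A(\cdot+iy)$, and put $L=L_0$. By Avila's global theory
\cite{A}, $L_y/2\pi$ is convex and piecewise affine in $y$, with integer
slopes. Its right slope at $0$ is the acceleration $\omega$. Its right slope
at the first turning point $y\geq0$ is the $T$-acceleration $\bar\omega$ of
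Ge--Jitomirskaya--You \cite{GJY,GJY2}. A spectral energy is supercritical if
$L>0$, subcritical if $L=\omega=0$, and critical if $L=0<\omega$. It is of
\emph{Type I} if $\bar\omega=1$. We write $\Sigma^1_{v,\alpha}$ for the set of
Type I spectral energies.

Ge--Jitomirskaya--You conjectured that no gap collapses in the Type I class
\cite{GJY,You}. This was proved at supercritical energies by Li--Xu--Zhou
\cite{LXZ}, and at subcritical energies by Li \cite{Li} and by Ge \cite{Ge},
following an announcement in \cite{GJY2}. The critical case is left open in
\cite{Li}. To our knowledge, critical results have been confined to the almost
Mathieu operator and its unitary analogue \cite{BF,AYZc,BFL}. We remove the
restriction on the regime.

\begin{theorem}\label{thm:main}
Let $\alpha\in\R\setminus\Q$ and $v\in C^\omega(\T,\R)$. If
$E\in\Sigma^1_{v,\alpha}$ and $N_{v,\alpha}(E)\equiv k\alpha\pmod\Z$ for some
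$k\in\Z$, then $E$ is an endpoint of an open spectral gap.
\end{theorem}

\begin{corollary}\label{cor:amo}
For every $\alpha\in\R\setminus\Q$ and $r>0$ there is $\delta>0$ with the
following property. If $v$ is real on $\T$, holomorphic on $|\Im x|<r$, and
satisfies $|v(x)-2\cos2\pi x|<\delta$ there, then all labelled gaps of
$H_{v,\alpha,x}$ are open.
\end{corollary}

The subcritical case of Theorem~\ref{thm:main} is \cite[Theorem~1.1]{Li}, and
we do not reprove it. The critical and supercritical cases both follow from
the next theorem, which needs no Schr\"odinger structure. Let $R_\theta$ be
the rotation by the angle $\theta$. Let $\rho(A)\in\R/\Z$ be the fibered
rotation number of the action on $\R\mathbb P^1$, normalized by
$\rho(R_\theta)=\theta/\pi$.

\begin{theorem}\label{thm:cocycle}
Let $\alpha\in\R\setminus\Q$, and let $A\in C^\omega(\T,\SL(2,\R))$ be
homotopic to a constant. Assume that $\omega(A)=1$ and
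$\rho(A)\equiv k\alpha\pmod\Z$ for some $k\in\Z$. Then, for one choice of
sign and all small $\theta>0$, the cocycle $AR_{\pm\theta}$ is uniformly
hyperbolic and has rotation number $\rho(A)$.
\end{theorem}

The statement fails for $\omega=2$: the potential $2\cos4\pi x$ has no gap
with odd label. See \cite{LWWZ} for collapsed gaps at higher acceleration
without such a symmetry.

\subsection{Earlier methods and new ingredients}
The proofs in \cite{AYZ,LXZ,Li,Ge} extend Puig's argument \cite{P}. Either
the cocycle or the center of its Aubry dual is subcritical, hence almost
reducible, and duality bounds the parabolic coefficient from below. At a
critical energy neither side is subcritical, so this scheme cannot start.

Another approach is to follow a gap as a parameter varies, using the Lyapunov
exponent inside the gap. It goes back to Riedel \cite{R}, who studied critical
points of $L$ in the almost Mathieu gaps. Borgnia--Faust--Li \cite{BFL},
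following \cite{BF}, reach the critical coupling from noncritical ones by
proving that the height of a gap is monotone in the coupling.\footnote{We know
\cite{BF,AYZc} only through the accounts in \cite{BFL,LWWZ}.} That principle
is the closest antecedent of Section~\ref{sec:prop}. It concerns explicit
self-dual families, whereas a general Type I cocycle has neither a coupling
constant nor a self-duality.

We use $h=L_\varepsilon-2\pi\varepsilon$ in place of $\log\lambda$, and
measure a gap by $\gamma=L-h$. There are three steps. First, an index
computation shows that acceleration one leaves only two essential
deformations which fix the multiplier data at height $\varepsilon$, and that
one of them, $w$, is monotone. Second, at a point of a gap where $\gamma$ is
critical along $w$, the Hilbert transform of the hyperbolic splitting solves
a cohomological equation whose right side is a multiple of $w$. This produces
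a holomorphic function with nonnegative real part, and from it the inequality
\begin{equation}\label{eq:intro}
d\gamma\leq C\gamma\qquad\text{in directions along which $h$ increases}.
\end{equation}
Thus a collapsed gap stays collapsed throughout a cone of perturbations.
Third, this cone contains a cocycle conjugate to a trigonometric polynomial of
degree one. Among such cocycles, \eqref{eq:intro} carries the collapse to the
almost Mathieu operator at arbitrarily large coupling, where perturbation
theory of finite order rules it out.

The third step is modelled on Birkhoff's treatment of $q$-difference equations
\cite{B} and on the straightening of Douady--Hubbard \cite{DH}. We also use
the complexification of monotone families from \cite{AK}. The proof of
Theorem~\ref{thm:cocycle} uses neither almost reducibility nor Aubry duality.

\subsection{Organization of the paper}
Section~\ref{sec:pre} collects standard facts. Section~\ref{sec:def}
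constructs the direction $w$. Section~\ref{sec:prop} proves \eqref{eq:intro}
and the propagation of collapse. Section~\ref{sec:str} carries out the
reduction to degree one and proves the theorems. The appendix treats large
coupling.

\section{Preliminaries}\label{sec:pre}
Put $z=e^{2\pi ix}$, $\tau f=f(\cdot+\alpha)$ and $D=\tau-1$. A function on a
horizontal circle is expanded as $f=\sum\widehat f_nz^n$. Real and imaginary
parts of matrices are taken entrywise. Set
\[
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
\]
so that $R_\theta=e^{\theta J}$. For traceless matrices let
$\langle X,Y\rangle=\frac12\tr XY$ and $Q(X)=\langle X,X\rangle=-\det X$.
We abbreviate ``uniformly hyperbolic'' to UH, and use the following facts.
\begin{enumerate}[label=(P\arabic*),leftmargin=*,itemsep=3pt]
\item For an analytic $\SL(2,\C)$ cocycle, $y\mapsto L_y$ is convex and
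piecewise affine with slopes in $2\pi\Z$. The cocycle $A(\cdot+iy_0)$ is UH if
and only if $L_{y_0}>0$ and $L_y$ is affine near $y_0$. In that case the
splitting is holomorphic in $x$ and in parameters \cite{A}.
\item On continuous $\SL(2,\R)$ cocycles homotopic to a constant, $\rho$ is
continuous, and is monotone with respect to lifts of the projective action.
A $\mathrm{PSL}(2,\R)$ conjugacy shifts $\rho$ by an element of $\alpha\Z$, and
$\rho(S_E^v)\equiv-N_{v,\alpha}(E)$. A cocycle is UH if and only if $\rho$ is
constant on a $C^0$ neighborhood of it. See \cite{JM,ABD}.
\end{enumerate}
Along families we use continuous real lifts of $\rho$. As in \cite{ABD}, a
cocycle is \emph{unlocked} if $\rho$ has neither a local maximum nor a local
minimum there, in the $C^0$ topology. This property is invariant under
conjugacy.

Call $Z\in C(\T,\mathrm{sl}(2,\R))$ \emph{positive} if $\det(p,Z(x)p)>0$ for
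all $x$ and all $p\in\R^2\setminus\{0\}$. Equivalently, $Z=JS$ with $S$
positive definite. A $C^1$ family $A_t$ is \emph{monotone} if
$A_t^{-1}\partial_tA_t$ is positive. Its lifts then increase at a definite
speed, whereas a $C^0$ perturbation of size $s$ moves them by $O(s)$. Hence
(P2) gives:
\begin{enumerate}[label=(M\arabic*),leftmargin=*,itemsep=3pt]
\item If $\rho(A_t)$ is constant on an open interval, then $A_t$ is UH there.
\item $A_0$ is unlocked if and only if $\rho(A_t)\ne\rho(A_0)$ for all $t\neq0$.
\item If $A_0$ is unlocked and $\|A_{s,t}-A_t\|_{C^0}\leq Cs$, then for small
$s,t$ with $|t|>C's$ the difference $\rho(A_{s,t})-\rho(A_0)$ is nonzero and
has the sign of $t$.
\end{enumerate}
The same holds for $t\mapsto S^v_{E-t}$, since its second iterate is monotone.

Suppose $A$ is UH on a horizontal circle. Choose a frame $B=(u,\tilde u)$ of
unstable and stable vectors with $\det B=1$, so that
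\begin{equation}\label{eq:frame}
A(x)B(x)=B(x+\alpha)\diag\bigl(\mu(x),\mu(x)^{-1}\bigr).
\end{equation}
For real $A$ on $\T$ we take $B$ real, with $B(x+1)=\pm B(x)$. We have
$L_y=\int\log|\mu|$, so the slope of $L_y$ is $-2\pi$ times the winding number
of $\mu$. For traceless $Z$ write
\[
B^{-1}ZB=\begin{pmatrix}Z^0&Z^+\\Z^-&-Z^0\end{pmatrix},\qquad
\delta_AZ=A^{-1}(\tau Z)A-Z.
\]
Then $Z^0=\langle B\sigma_3B^{-1},Z\rangle$, $Z^+=-\det(\tilde u,Z\tilde u)$,
$Z^-=\det(u,Zu)$ and $Q(Z)=(Z^0)^2+Z^+Z^-$. Moreover,
\begin{equation}\label{eq:delta}
(\delta_AZ)^0=DZ^0,\qquad(\delta_AZ)^\pm=(\mu^{\mp2}\tau-1)Z^\pm .
\end{equation}
Differentiating \eqref{eq:frame} in a parameter, or in $x$, gives
\begin{equation}\label{eq:var}
\dot\mu/\mu=(A^{-1}\dot A)^0-D\bigl((\dot BB^{-1})^0\bigr).
\end{equation}
We identify a tangent vector $\dot A$ with $A^{-1}\dot A$. Finally, put
$q(u)=\Im(u_1\bar u_2)$ for $u\in\C^2$. This form is invariant under
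$\SL(2,\R)$.

\begin{lemma}\label{lem:wind}
Let $A_*\in C(\T,\SL(2,\R))$ be homotopic to a constant. There is $\eta_0>0$
with the following property. Let $A\in C(\T,\SL(2,\C))$ be $\eta_0$-close to
$A_*$, and let $u\in C(\T,\C^2\setminus\{0\})$ satisfy $Au=\mu\,\tau u$. If
$\pm q(u)\geq-\eta_0\|u\|^2$ on $\T$ with a fixed sign, then $\mu$ has winding
number zero.
\end{lemma}
\begin{proof}
By complex conjugation we may take the sign $+$. Let $l(u)=u_1+iu_2$, so that
$|l(u)|^2=\|u\|^2+2q(u)$. For small $\eta_0$ the set
$\mathcal D=\{l(u)=1,\ q(u)\geq-\eta_0\|u\|^2\}$ is a disc, and $l(Mu)\neq0$
whenever $u\in\mathcal D$ and $M$ is $\eta_0$-close to a value of $A_*$.
Normalize $u$ by $l(u)=1$. This does not change the winding number of $\mu$,
and now $\mu=l(Au)$. Deform $A$ linearly to $A_*$, then $u$ to $(1,-i)/2$
within $\mathcal D$, then $A_*$ to a constant within $\SL(2,\R)$. The function
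$l(Au)$ never vanishes along the way.
\end{proof}

\section{Deformation space}\label{sec:def}
In this section and the next, $A_*\in C^\omega(\T,\SL(2,\R))$ is
\emph{homotopic to a constant, unlocked, and has $\omega(A_*)=1$}. Fix
$\varepsilon>0$ such that $A_*$ is holomorphic and
$L_y(A_*)=L(A_*)+2\pi|y|$ for $|y|<2\varepsilon$. By (P1), $A_*$ is UH on
every circle $\Im x=y\in(0,2\varepsilon)$, and its multiplier has winding
number $-1$.

Let $\Gamma=\{\Im x=\varepsilon\}$ and let $\cW$ be the Sobolev algebra
$H^1(\Gamma)$. Let $P_-$ be the projection onto the modes $n<0$, and
$\cW_-=P_-\cW$. The commutator of $P_-$ with multiplication by $f\in\cW$ is
compact, since it has finite rank when $f$ is a trigonometric polynomial. Let
$\mathcal B$ be the real algebra of functions holomorphic on
$|\Im x|<\varepsilon$, real on $\T$, and with boundary values in $\cW$. It
carries the norm of $\cW$. The relation
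$\widehat f_{-n}=\overline{\widehat f_n}$ shows that $P_-:\mathcal B\to\cW_-$
is onto with kernel $\R$, and that $1-P_-:\mathcal B\to\cW$ is compact.
Testing against real trigonometric polynomials gives the following
\emph{reflection principle}. If $f\in H^{-1}(\Gamma)$ and
$\Re\int_\Gamma fg=0$ for all $g\in\mathcal B$, then $if$ is the boundary value
of a function holomorphic on $|\Im x|<\varepsilon$ and real on $\T$.

Put $\g=\mathrm{sl}(2,\mathcal B)$. Let $\cU$ be a neighborhood of $A_*$ in
$\SL(2,\mathcal B)$, to be shrunk finitely many times. Constants $C$ are
uniform over $\cU$.

At $A_*$, the operators $\mu^{-2}\tau$ and $(\mu^2\tau)^{-1}$ have spectral
radius less than one on $\cW$. Indeed, products of $n$ consecutive translates
of $\mu^{-2}$ decay exponentially in $C^0$, and taking the $H^1$ norm costs a
factor $O(n)$. The same is true on the algebra of functions holomorphic on the
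collar $\varepsilon/2<\Im x<\varepsilon$ with $H^1$ boundary values. By
\eqref{eq:delta} and the implicit function theorem, every $A\in\cU$ has a
frame \eqref{eq:frame} in this algebra, depending analytically on $A$. So does
every nearby complex cocycle. The bounds on the spectral radii persist, and
$\mu=z^{-1}e^{\ell_A}$ with $\ell_A$ in the same algebra. Unless stated
otherwise, $Z^0$ and $Z^\pm$ refer to this frame. Define
\[
\Xi=B\sigma_3B^{-1},\qquad\chi_A(Z)=\int_\Gamma Z^0\,dx,\qquad
h(A)=L_\varepsilon(A)-2\pi\varepsilon,\qquad\gamma=L-h.
\]
By \eqref{eq:var}, $dh_A=\Re\chi_A$. By (P1), $L_y=\max\{L,h+2\pi|y|\}$ for
$|y|\leq\varepsilon$. Thus $\gamma\geq0$, with equality exactly when
$\omega=1$, and
\begin{equation}\label{eq:UH}
\text{if }h(A)\geq0,\text{ then}\qquad A\text{ is UH}\iff\gamma(A)>0.
\end{equation}
Also $h(A_*)=L(A_*)\geq0$, $\gamma(A_*)=0$, and $\gamma$ is upper
semicontinuous. Set
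\[
\pi_A:\g\to\cW_-\oplus\C,\quad\pi_AZ=(P_-Z^0,\chi_A(Z)),\qquad
\cN_A=\{Z\in\g:P_-Z^0=0\}.
\]
By \eqref{eq:delta}, $\delta_A\cN_A\subset\ker\pi_A$. Working in $\cN_A$ will
spare us from inverting $D$.

\begin{proposition}\label{prop:def}
For $\cU$ small enough and $A\in\cU$, the following hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $\pi_A$ has a bounded right inverse $\varsigma_A$, analytic in $A$.
\item The real vector space $\mathcal P_A=\ker\pi_A/\delta_A\cN_A$ has
dimension two.
\item There are $w(A),K(A)\in\g$, bounded and analytic in $A$, such that
$w(A)$ is uniformly positive, and $w(A)-\delta_AK(A)$ lies in $\ker\pi_A$ and
is nonzero in $\mathcal P_A$.
\end{enumerate}
\end{proposition}

The homotopy assumption enters through the next lemma.

\begin{lemma}\label{lem:sign}
For every $\zeta\in\C\setminus\{0\}$ there is a positive $Z\in\g$ with
$\Im(\zeta\chi_{A_*}(Z))>0$. In particular, at $A_*$ the function $\zeta\Xi$
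does not extend holomorphically across $\T$ with real values on $\T$.
\end{lemma}
\begin{proof}
Suppose the first assertion fails. On $0<\Im x<2\varepsilon$ write
$\zeta\Xi=J\Psi$. Then $\Psi$ is symmetric, $\det\Psi=-\zeta^2$, and
$A_*^\top(\tau\Psi)A_*=\Psi$. Since
$\langle J\Psi,JS\rangle=-\frac12\tr(\Psi J^\top SJ)$, we have
$\Im\int_\Gamma\tr(\Psi S)\geq0$ for every real trigonometric polynomial $S$
that is positive definite on $\T$. Hence the matrices
$\widehat{\mathfrak m}_n=(\widehat\Psi_n-\overline{\widehat\Psi_{-n}})/2i$ are
the Fourier coefficients of a positive semidefinite matrix measure
$\mathfrak m$. Decompose
\[
\Psi=\Psi_1+\Psi_2,\qquad
\Psi_1=i\widehat{\mathfrak m}_0+2i\sum_{n>0}\widehat{\mathfrak m}_nz^n.
\]
Then $\Im\Psi_1$ is the Poisson integral of $\mathfrak m$, while $\Psi_2$ is
holomorphic near $\T$ and real on $\T$. Therefore $\Im\Psi(x+iy)\geq-Cy$ for
small $y>0$. If $J\Psi u=\pm\zeta u$, then
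\begin{equation}\label{eq:eig}
u^*\Psi u=\mp2i\zeta\,q(u),\qquad u^*(\Im\Psi)u=\mp2(\Re\zeta)\,q(u).
\end{equation}
If $\Re\zeta\ne0$, the unstable vector at a small height $y$ thus satisfies
the hypothesis of Lemma~\ref{lem:wind}. This is impossible, because $\mu$ has
winding number $-1$.

Let $\Re\zeta=0$. The Herglotz function $\Psi_1$ has boundary values almost
everywhere on $\T$, hence so does $\Psi$, and $\Im\Psi\geq0$ there. By
\eqref{eq:eig}, $\Im\Psi$ annihilates both eigenvectors of $J\Psi$. So $\Psi$
is almost everywhere real, and it is definite since $\det\Psi>0$. Its sign is
invariant under $\tau$, hence almost everywhere constant. For a suitable
$C_0\in\R$, the boundary values of $\tr\Psi_1+C_0$ are therefore almost all
positive or almost all negative. If $\mathfrak m\neq0$, then
$\arg(\tr\Psi_1+C_0)$ is harmonic in $|z|<1$ with values in $(0,\pi)$, and its
boundary values are almost all $0$ or almost all $\pi$. This is absurd, so
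$\Psi=\Psi_2$. Now $\Psi$ is continuous up to $\T$ and definite there. By
\eqref{eq:eig}, $q(u)\ne0$ at small heights, and Lemma~\ref{lem:wind} gives
the same contradiction.

Finally, a real extension of $\zeta\Xi$ would make $\zeta\chi_{A_*}$ real on
$\g$, by Cauchy's theorem.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:def}]
Consider $Z\mapsto(P_-Z^0,P_-Z^+,P_-Z^-)$ from $\g$ to $\cW_-^3$. Up to a
compact operator, it is $P_-$ followed by a Toeplitz operator with the
invertible symbol $\operatorname{Ad}B^{-1}$. So it is Fredholm. Consequently
$\pi_A$ has closed range, and
\[
\mathcal J:\cN_A\to\cW_-^2,\qquad\mathcal JZ=(P_-Z^+,P_-Z^-),
\]
is Fredholm.

(i) Suppose $\pi_{A_*}$ is not onto. Then there is a nonzero
$\varrho\in H^{-1}(\Gamma)$, without negative modes, such that
$\Re\int_\Gamma\langle\varrho\Xi,Z\rangle=0$ for all $Z\in\g$. By reflection,
$i\varrho\Xi$ is the boundary value of some $V\not\equiv0$, holomorphic on
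$|\Im x|<\varepsilon$ and real on $\T$. The commutator $[V,\Xi]$ vanishes on
$\Gamma$, hence on $0<\Im x<\varepsilon$. Thus $V\otimes V/Q(V)$ is a
meromorphic extension of $\Xi\otimes\Xi$ to the whole strip. It inherits the
invariance of $\Xi\otimes\Xi$ under $A_*$. Its poles form a discrete set
invariant under $x\mapsto x+\alpha$, so there are none.

Near $x_0\in\T$ write $V=(x-x_0)^jV_1$ with $V_1(x_0)\neq0$. The absence of
poles forces $Q(V_1(x_0))\ne0$. So $\Xi=V_1/\sqrt{Q(V_1)}$ extends across
$x_0$, with real or purely imaginary values on $\T$. By connectedness the same
alternative holds on all of $\T$, contrary to Lemma~\ref{lem:sign}. Hence
$\pi_{A_*}$ has a right inverse $\varsigma_*$, and we take
$\varsigma_A=\varsigma_*(\pi_A\varsigma_*)^{-1}$.

(ii) Let $T_\pm=P_-(\mu^{\mp2}\tau-1)$ on $\cW_-$. By \eqref{eq:delta}, the
operator $\mathcal J\delta_A-(T_+\oplus T_-)\mathcal J$ is compact on $\cN_A$.
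For $0\leq t\leq1$ the operators
\[
t\mu^{-2}\tau-1,\qquad\mu^2\tau-t,\qquad z^{-2}e^{2t\ell_A}\tau
\]
are invertible on $\cW$ and commute with $P_-$ modulo compact operators. Their
compressions to $\cW_-$ are therefore Fredholm. It follows that $T_+$ has
index $0$, and that $T_-$ has the complex index of $z^{-2}\tau$ on $\cW_-$,
which is $-2$. So $\delta_A:\cN_A\to\cN_A$ is Fredholm of real index $-4$.

If $\delta_{A_*}Z=0$, then \eqref{eq:delta} gives $Z=\zeta\Xi$ with $\zeta$
constant, and Lemma~\ref{lem:sign} gives $Z=0$. Thus $\delta_{A_*}$ is bounded
below on $\cN_{A_*}$. Applying this to $Z-\varsigma_*(P_-Z^0,0)$, we get
\begin{equation}\label{eq:apriori}
\|Z\|\leq C\bigl(\|\delta_AZ\|+\|P_-Z^0\|\bigr),\qquad Z\in\g,
\end{equation}
first for $A=A_*$ and then, by perturbation, on $\cU$. Hence $\delta_A\cN_A$
has codimension $4$ in $\cN_A$. By (i), $\ker\pi_A$ has codimension $2$ in
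$\cN_A$.

(iii) The image under $\chi_{A_*}$ of the positive elements is a convex cone
in $\C$. By Lemma~\ref{lem:sign} it lies in no closed half-plane bounded by a
line through $0$, so it contains $0$. Choose a positive $w_*$ with
$\chi_{A_*}(w_*)=0$. Since $\alpha$ is irrational, there is a trigonometric
polynomial $f\in\cW_-$ with $Df$ as close to $P_-w_*^0$ as we wish. Set
\[
w(A)=w_*+\varsigma_A\bigl((Df,0)-\pi_Aw_*\bigr),\qquad K(A)=\varsigma_A(f,0).
\]
Then $w(A)$ is uniformly positive on a small $\cU$, and
$\pi_Aw=(Df,0)=\pi_A\delta_AK$.

Suppose $w(A)-\delta_AK(A)=\delta_AZ$ with $Z\in\cN_A$. By \eqref{eq:apriori},
$V=Z+K(A)$ has norm at most $C$. So
$\delta_{A_*}V=w(A)+O(\|A-A_*\|)$ is positive if $\cU$ is small. The family
$e^{t\tau V}A_*e^{-tV}$ is then monotone for small $t$ and has constant
rotation number. This contradicts (M2).
\end{proof}

Let $\Phi_t$ be the local flow of $\dot A=Aw(A)$. Its orbits are monotone
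families. Since $\chi_A(w(A))=0$, it preserves $h$.

\section{Propagation of collapse}\label{sec:prop}
The goal of this section is the following statement.

\begin{proposition}\label{prop:cone}
For every $\kappa>0$ there is $r>0$ with the following property. If
$A\in\SL(2,\mathcal B)$ satisfies
\[
\|A-A_*\|<r,\qquad h(A)-h(A_*)\geq\kappa\|A-A_*\|,\qquad\rho(A)=\rho(A_*),
\]
then $A$ is unlocked and $\omega(A)=1$.
\end{proposition}

In the next three lemmas, $A\in\cU$ is UH on $\T$. Let $(u,\tilde u)$ be its
real frame, and define $\Pi$ by $\Pi u=u$, $\Pi\tilde u=-\tilde u$. Then $\Pi$
is real analytic, $\delta_A\Pi=0$, and \eqref{eq:var} gives
$dL_A(W)=\int_\T\langle\Pi,W\rangle$. In particular $dL_A\circ\delta_A=0$.

Let $u_j(x)$ and $\tilde u_j(x)$ be the images of $u(x)$ and $\tilde u(x)$
under the $j$-th iterate of $A$. If $Y$ and $Z$ are continuous and
$(\delta_AY)^\pm=Z^\pm$ in the real frame, then summing \eqref{eq:delta} gives
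\begin{equation}\label{eq:sum}
Y^+=\sum_{j\geq0}\det\bigl(\tilde u_j,(\tau^jZ)\tilde u_j\bigr),\qquad
Y^-=\sum_{j<0}\det\bigl(u_j,(\tau^jZ)u_j\bigr).
\end{equation}
Put
\[
\mathsf S=\sum_{j\geq0}\|\tilde u_j\|^2,\qquad
\mathsf U=\sum_{j<0}\|u_j\|^2,\qquad\cE=\int_\T\mathsf S\mathsf U\,dx.
\]
We have $\|\tilde u\|^2\leq\mathsf S$, $\|u\|^2\leq C\mathsf U$ and
$\|u\|\|\tilde u\|\geq1$. In particular $\cE\geq C^{-1}$.

\begin{lemma}\label{lem:energy}
$\gamma(A)\,\cE\geq C^{-1}$.
\end{lemma}
\begin{proof}
Let $f(\theta)=L(Ae^{\theta J})$ for $\theta\in\C$. It is subharmonic,
$f(\bar\theta)=f(\theta)$, and $0\leq f\leq C$ for $|\theta|\leq2$. For real
$\sigma\neq0$, the matrix $e^{i\sigma J}$ contracts one of the two projective
discs $\{\pm q\geq0\}$ by the factor $e^{-2|\sigma|}$ in the standard disc
coordinate. Real matrices preserve both discs. So $Ae^{\theta J}$ is UH, and
$f$ is harmonic, off $\R$. The same holds near $\theta=0$.

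The Riesz decomposition on the unit disc reads
$f(\theta)=\int_{-1}^1\log|\theta-t|\,d\mathfrak n(t)+f_1(\theta)$. Here $f_1$
is harmonic, symmetric under conjugation, and has $C^2$ norm at most $C$ on
$|\theta|\leq1/2$. Hence, for $|\sigma|\leq1/2$,
\[
f(i\sigma)-f(0)\leq\frac{\sigma^2}2\int t^{-2}d\mathfrak n+C\sigma^2
\leq\sigma^2\bigl(|f''(0)|+C\bigr),
\]
where $f''$ is taken along $\R$. Differentiating the invariance of $\Pi$ in
$\theta$ gives $\delta_A\dot\Pi=[J,\Pi]$. In the real frame, $\dot\Pi^0=0$ and
$[J,\Pi]^\pm=\mp2J^\pm$. By \eqref{eq:sum}, $|\dot\Pi^+|=2\mathsf S$ and
$|\dot\Pi^-|=2\mathsf U$. Therefore
\[
|f''(0)|=\Bigl|\int_\T\langle\dot\Pi,J\rangle\Bigr|
\leq\int_\T\bigl(\mathsf S\|u\|^2+\mathsf U\|\tilde u\|^2\bigr)\leq C\cE,
\]
and $f(i\sigma)\leq L(A)+C\cE\sigma^2$.

For the opposite bound, let $\sigma$ be small. There is a uniform $c_0>0$ such
that, for $|y|\leq c_0|\sigma|$, the cocycle $A(\cdot+iy)e^{i\sigma J}$ still
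maps the contracted disc into its interior. By Lemma~\ref{lem:wind},
$L_y(Ae^{i\sigma J})$ is constant for these $y$. By convexity its slope is at
most $2\pi$ up to height $\varepsilon$. Choose the sign of $\sigma$ so that
$L_\varepsilon(Ae^{i\sigma J})\geq L_\varepsilon(A)-C\sigma^2$. Then
\[
f(i\sigma)\geq h(A)+2\pi c_0|\sigma|-C\sigma^2 .
\]
The two bounds give $2\pi c_0|\sigma|\leq\gamma(A)+C\cE\sigma^2$. Take
$|\sigma|$ to be a small constant multiple of $1/\cE$.
\end{proof}

Call $X$ \emph{admissible} if
\[
X\in\widehat\Pi_0+2\sum_{n>0}\widehat\Pi_nz^n+i\g .
\]
Such an $X$ is holomorphic on $0\leq\Im x<\varepsilon$, has boundary values in
$\cW$, and satisfies $\Re X=\Pi$ on $\T$. By Cauchy's theorem,
\begin{equation}\label{eq:dL}
\int_\T\langle\Pi,W\rangle=\Re\int_\Gamma\langle X,W\rangle
\end{equation}
for $W\in\g$, and also when $W$ has only $L^2$ boundary values. We write
$w=w(A)$ and $K=K(A)$.

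\begin{lemma}\label{lem:X}
If $dL_A(w)=0$, there are an admissible $X$ and $c\in\R$ such that
\[
\delta_AX=icw,\qquad P_-\varphi=0,\quad\text{where }\varphi:=X^0-icK^0 .
\]
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:def}(i), there is an admissible $X$ with $P_-X^0=0$.
On $\T$, the function $\xi=-i\delta_AX$ equals $\delta_A(\Im X)$ and is real.
By Schwarz reflection $\xi\in\g$, and $dL_A(\xi)=0$. Since $\xi^0=-iDX^0$, we
also have $\xi\in\ker\pi_A$.

The functional $dL_A$ descends to the plane $\mathcal P_A$. Suppose it is
nonzero there. Then its kernel is spanned by the class of $w-\delta_AK$. So
$\xi=c(w-\delta_AK)+\delta_AZ$ for some $c\in\R$ and $Z\in\cN_A$, and
$X-iZ+icK$ has the required properties.

Suppose instead that $dL_A$ vanishes on $\ker\pi_A$. Then
$dL_A(W)=\Re\int_\Gamma\varrho W^0$ for some $\varrho\in H^{-1}(\Gamma)$
without negative modes. Since $dL_A\circ\delta_A=0$ and $\pi_A$ is onto,
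$\Re\int_\Gamma\varrho\,Df=0$ for all $f\in\cW_-$. So $\varrho$ is constant.
By \eqref{eq:dL} and the reflection principle, $X-\varrho\Xi\in i\g$ on
$\Gamma$. Thus some admissible function equals $\varrho\Xi$ on $\Gamma$, and
it has the required properties with $c=0$.
\end{proof}

We can now prove \eqref{eq:intro}.

\begin{lemma}\label{lem:ineq}
For every $\kappa>0$ there are a neighborhood $\cU_\kappa$ of $A_*$ and
$C_\kappa>0$ with the following property. If $A\in\cU_\kappa$ is UH and
$dL_A(w(A))=0$, then
\[
d\gamma_A(W)\leq C_\kappa\gamma(A)\qquad
\text{for all }W\in\g\text{ with }\|W\|\leq2,\ dh_A(W)\geq\kappa .
\]
\end{lemma}
\begin{proof}
Take $X,c,\varphi$ from Lemma~\ref{lem:X}, write $\gamma=\gamma(A)$, and set
\[
F=1-Q(X),\qquad p=\Re\widehat F_0 .
\]

\emph{Step 1: positivity on $\T$.} On $\T$ we have $X=\Pi+iY$ with $Y$ real
and $\delta_AY=cw$. Since $Q(\Pi)=1$, we get $\Re F=Q(Y)$. In the real frame,
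\eqref{eq:sum} and the positivity of $w$ give
\[
\Re F=(Y^0)^2+Y^+Y^-\geq C^{-1}c^2\,\mathsf S\mathsf U\geq0 .
\]
The Fourier coefficients of a nonnegative function are bounded by its mean.
Together with Lemma~\ref{lem:energy}, this yields
\begin{equation}\label{eq:pos}
\bigl|\widehat F_n+\overline{\widehat F_{-n}}\bigr|\leq2p\quad(n\geq1),\qquad
c^2\leq C\gamma p .
\end{equation}

\emph{Step 2: estimates on $\Gamma$.} From now on all norms and frame
components are taken on $\Gamma$. Put
\[
\widehat\varphi_0=a+ib,\qquad m=\|\varphi\|_2,\qquad
\nu=\|\varphi-\widehat\varphi_0\|_2,\qquad\mathsf e=|c|m+c^2 .
\]
From $\delta_AX=icw$ and \eqref{eq:delta},
\begin{equation}\label{eq:small}
\|X^\pm\|_\infty+\|D\varphi\|_\infty\leq C|c|.
\end{equation}
Consequently
\begin{equation}\label{eq:F}
\|F-1+\varphi^2\|_2\leq C\mathsf e,\qquad p=1-a^2+b^2+O(\mathsf e),
\end{equation}
where we used that $\varphi^2$ has mean $\widehat\varphi_0^{\,2}$. Also,
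\eqref{eq:dL} becomes
\[
\int_\T\langle\Pi,W\rangle
=\Re\bigl((a+ib)\chi_A(W)\bigr)+O\bigl((\nu+|c|)\|W\|_2\bigr).
\]
Apply this first to $A^{-1}\partial_xA$, which is bounded in $L^2(\Gamma)$. By
\eqref{eq:var}, the left side is $0$, because the real multiplier does not
wind, while $\chi_A(A^{-1}\partial_xA)=-2\pi i$. Then apply it to $W$ as in
the statement. We obtain
\begin{equation}\label{eq:dgamma}
|b|\leq C(\nu+|c|),\qquad d\gamma_A(W)=(a-1)\,dh_A(W)+O(\nu+|c|).
\end{equation}

\emph{Step 3: the oscillation of $\varphi$.} We claim that for every $\eta>0$,
\begin{equation}\label{eq:osc}
\nu m\leq4\|\varphi^2-\widehat\varphi_0^{\,2}\|_2\leq\eta p+C_\eta\mathsf e .
\end{equation}
Since $\varphi^2$ has no negative modes, \eqref{eq:F} gives
$\|P_-F\|_2\leq C\mathsf e$. By \eqref{eq:pos}, the modes $n>M$ of $F$ have
total norm at most $Ce^{-2\pi\varepsilon M}p+C\mathsf e$. By \eqref{eq:F}, the
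same is true for $\varphi^2$. By \eqref{eq:small}, the modes $1\leq n\leq M$ of
$\varphi^2$ have total norm at most $C_M\|D(\varphi^2)\|_2\leq C_M'\mathsf e$.
Choosing $M$ large proves the second inequality. Only finitely many divisors
$e^{2\pi in\alpha}-1$ have been used.

For the first inequality, multiply $\varphi$ by a unimodular constant so that
$\widehat\varphi_0\geq0$, and let $d=\min_\pm|\varphi\pm\widehat\varphi_0|$.
Since $\varphi$ has no negative modes,
$\nu=\sqrt2\|\Im\varphi\|_2\leq\sqrt2\|d\|_2$. Pointwise,
$|\varphi^2-\widehat\varphi_0^{\,2}|\geq d\max\{d,\widehat\varphi_0\}$. So each
of $\nu^2$ and $\nu\widehat\varphi_0$ is at most
$2\|\varphi^2-\widehat\varphi_0^{\,2}\|_2$. As $m\leq\nu+\widehat\varphi_0$,
the claim follows.

\emph{Step 4: conclusion.} Below, $C$ does not depend on $\eta$. We first fix
$\eta$ small. We then shrink $\cU_\kappa$ so that $\gamma$ is small in terms
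of $\eta$, which is possible by upper semicontinuity.

We have $m^2=a^2+b^2+\nu^2$ and $\nu^2\leq\nu m$. By \eqref{eq:pos},
$\mathsf e\leq C\sqrt\gamma\,(p+m^2)$. So \eqref{eq:F}--\eqref{eq:osc} give
\[
p+m^2=1+2b^2+\nu^2+O(\mathsf e)\leq1+(C\eta+C_\eta\sqrt\gamma)(p+m^2).
\]
Hence $p+m^2\leq2$, and $\mathsf e\leq C|c|\leq C\sqrt{\gamma p}$. Put
$\Delta=\eta p+C'_\eta\gamma$ with $C'_\eta$ large enough. The
arithmetic--geometric mean inequality and \eqref{eq:F}--\eqref{eq:osc} now give
\[
|c|+\nu m+\nu^2+|p-(1-a^2)|\leq C\Delta .
\]
Note that $\Delta\leq2\eta+C_\eta'\gamma$ is small. If $a\leq1/2$, then
\eqref{eq:dgamma} gives $d\gamma_A(W)\leq-\kappa/2+C\sqrt\Delta<0$. If
$a>1/2$, then $m>1/2$, so $\nu\leq C\Delta$. Since $1\le 1+a\leq3$, we also have
$1-a\geq p/3-C\Delta$. Therefore
\[
d\gamma_A(W)\leq-\frac{\kappa p}3+C\eta p+CC_\eta'\gamma\leq CC'_\eta\gamma,
\]
provided $C\eta\leq\kappa/3$.
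\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cone}]
We may assume $A\ne A_*$. Write $A=A_*e^{s_1W}$ with $\|W\|=1$ and $s_1>0$.
For small $r$, $s_1$ is comparable to $\|A-A_*\|$, and
$dh_{A_*}(W)\geq2\kappa'$ with $\kappa'=\kappa/C$. Consider
\[
A_{s,t}=\Phi_t(A_*e^{sW}),\qquad
A_{s,t}^{-1}\partial_sA_{s,t}=W+O(|t|).
\]
Choose $t_0>0$, independent of $W$, so that for $s,|t|\leq t_0$ the cocycle
$A_{s,t}$ lies in $\cU_{\kappa'}$, and this tangent vector has norm at most $2$
and satisfies $dh\geq\kappa'$. Let
\[
\mathcal Z=\{(s,t)\in[0,s_1]\times[-t_0,t_0]:\rho(A_{s,t})=\rho(A_*)\}.
\]
By (M3), $|t|\leq C's$ on $\mathcal Z$. We take $r$ so small that
$s_1<t_0$ and $C's_1<t_0$. Since $\Phi_t$ preserves $h$, we have
$h(A_{s,t})\geq h(A_*)\geq0$ on $\mathcal Z$.

The upper semicontinuous function $e^{-(C_{\kappa'}+1)s}\gamma(A_{s,t})$
attains its maximum over the compact set $\mathcal Z$ at some $(s,t)$. Suppose
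the maximum is positive. Then $s>0$, because $\gamma(A_*)=0$. By
\eqref{eq:UH}, $A_{s,t}$ is UH, so $\rho$ is constant near it. Maximality then
gives
\[
\partial_t\gamma=0,\qquad\partial_s\gamma\geq(C_{\kappa'}+1)\gamma .
\]
The first relation says that $dL(w)=0$ at $A_{s,t}$, so the second contradicts
Lemma~\ref{lem:ineq}.

Hence $\gamma=0$ on $\mathcal Z$. In particular $\omega(A)=1$, and no point of
$\mathcal Z$ is UH. By (M1), $t=0$ is the only point with
$(s_1,t)\in\mathcal Z$. By (M2), $A$ is unlocked.
\end{proof}

\section{Straightening}\label{sec:str}
We say that a real cocycle has \emph{degree one} if it has the form
$Gz^{-1}+G_0+\overline Gz$ with constant matrices $G$ and $G_0$.

\begin{proposition}\label{prop:str}
Let $A_*$ be as in Section~\ref{sec:def}. There is an unlocked cocycle
$\widetilde A$ of degree one, homotopic to a constant, with
$\omega(\widetilde A)=1$ and $\rho(\widetilde A)-\rho(A_*)\in\alpha\Z+\Z$.
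\end{proposition}
\begin{proof}
We first find a nearby unlocked cocycle $A$ with
\begin{equation}\label{eq:cob}
P_-\ell_A\in D\cW_- .
\end{equation}
By Proposition~\ref{prop:def}(i), there is $W$ with $dh_{A_*}(W)>0$. Let
$A'=A_*e^{sW}$ with $s>0$ small. Let $f$ be a tail of the Fourier series of
$P_-\ell_{A'}$ with $\|f\|\leq s$. Starting at $A'$, follow
$\dot A=-A\varsigma_A(f,0)$ for unit time. By \eqref{eq:var}, $h$ does not
change, and $P_-\ell$ changes by $-f$ modulo $D\cW_-$. Trigonometric
polynomials in $\cW_-$ belong to $D\cW_-$, so the endpoint $A''$ satisfies
\eqref{eq:cob}.

Since $P_-w^0=DP_-K^0$, formula \eqref{eq:var} shows that $\Phi_t$ preserves
\eqref{eq:cob}. By (M3), there is $t=O(s)$ such that $A=\Phi_t(A'')$ has
$\rho(A)=\rho(A_*)$. Moreover $\|A-A_*\|\leq Cs$ and $h(A)-h(A_*)\geq s/C$.
For small $s$, Proposition~\ref{prop:cone} shows that $A$ is unlocked and
$\omega(A)=1$.

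It remains to conjugate $A$ analytically to a cocycle of degree one. Write
$P_-\ell_A=D\psi$ and replace $B$ by $B\diag(e^\psi,e^{-\psi})$. The new frame
is holomorphic on the collar. Now $z\mu$ extends to a nonvanishing holomorphic
function on the disc $|z|<e^{-\pi\varepsilon}$.

Put $B^\sharp(x)=\overline{B(\bar x)}$. Glue the trivial rank two bundle over
the annulus $|\Im x|<\varepsilon$ to the trivial bundles over the discs
$|z|<e^{-\pi\varepsilon}$ and $|z|>e^{\pi\varepsilon}$ of the Riemann sphere,
using $B$ and $B^\sharp$. A global section of the resulting bundle
$\mathcal V$ is a holomorphic map $g$ on the annulus such that $B^{-1}g$ and
$(B^\sharp)^{-1}g$ extend to the respective discs. The involution
$g\mapsto g^\sharp$ acts on sections. In the disc around $0$, $A$ acts by
$\diag(\mu,\mu^{-1})$, which has a simple pole at $0$ and no other. The same
holds at $\infty$. Since $\det B=1$, the Birkhoff--Grothendieck theorem
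\cite{Gr} gives $\mathcal V\cong\mathcal O(n)\oplus\mathcal O(-n)$ for some
$n\geq0$.

Suppose $n=0$. Take a basis of sections fixed by $\sharp$ as the columns of a
matrix $M$. Then $\det M$ is a nonzero real constant, which we normalize to
$1$. The matrix $\widetilde A=(\tau M)^{-1}AM$ is real on $\T$ and meromorphic
on the sphere, with at most simple poles at $0$ and $\infty$ and no others.
So it has degree one.

Suppose $n\geq1$. Up to a scalar, there is a unique nonzero section vanishing
to order $n$ at $\infty$, and it has no other zero. Multiply it by $z^{n/2}$.
We obtain $g$ with $g(x+1)=(-1)^ng(x)$, vanishing to order $n/2$ at both $0$
and $\infty$. By uniqueness we can scale $g$ so that $g^\sharp=g$. The function
$b=\det(Ag,\tau g)$ is holomorphic on $\C\setminus\{0\}$, of order at least
$n-1\geq0$ at both ends. So $b$ is a real constant.

If $b=0$, then $Ag=\mu_1\tau g$, where $\mu_1$ is holomorphic and nonvanishing
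on the strip and real on $\T$. Then $L_y=|\int\log|\mu_1(x+iy)|\,dx|$ is
constant in $y$, contrary to $\omega(A)=1$. Hence $b\neq0$. The matrix
$M=(\tau^{-1}(Ag),g/b)$ has determinant one, and
\[
\widetilde A=(\tau M)^{-1}AM=\begin{pmatrix}\vartheta&1/b\\-b&0\end{pmatrix},
\qquad\vartheta=b^{-1}\det\bigl(A\,\tau^{-1}(Ag),\tau g\bigr).
\]
The function $\vartheta$ is holomorphic on $\C\setminus\{0\}$, of order at
least $n-2\geq-1$ at both ends. So $\widetilde A$ again has degree one. In both
cases the remaining assertions follow from invariance under conjugacy.
\end{proof}

\begin{proposition}\label{prop:model}
A cocycle of degree one which is homotopic to a constant and has $\omega=1$
and $\rho\in\alpha\Z+\Z$ is not unlocked.
\end{proposition}
\begin{proof}
\emph{Step 1: continuation.} For a cocycle of degree one, $\det G=0$, and
$zA\to G$ as $\Im x\to+\infty$. So $L_y-2\pi y$ tends to $\log|\tr G|$, and by
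convexity it is nonincreasing. Hence, if $L_y$ has slope $2\pi$ at some height
$\varepsilon$, then $\tr G\neq0$ and $h=\log|\tr G|$. In particular $\omega=1$
implies $|\tr G|\geq1$. Conversely, suppose $|\tr G|\geq1$ and $A$ is not UH.
Then $L_y\geq2\pi y$, and (P1) forces $\omega=1$.

We use the two families
\[
S_E^{2\lambda\cos2\pi x}\qquad\text{and}\qquad
A^\pm_{a,b,\theta}=R_\theta e^{a\sigma_3}
\bigl(\cosh b+\sinh b\,(\sigma_3\cos2\pi x\pm\sigma_1\sin2\pi x)\bigr),
\]
where $\lambda,a,b>0$. For these, $|\tr G|$ equals $\lambda$ and
$\sinh a\sinh b$, respectively. Let $t$ stand for $-E$ or for $\theta$, so
that (M1)--(M3) apply in $t$. Let the other parameters follow a smooth path,
indexed by $s\in[0,1]$, along which $\log|\tr G|$ is nonnegative and has
positive derivative. Fix a value $\rho_0$ of the lifted rotation number. The
set $I_s=\{t:\rho=\rho_0\}$ is a nonempty interval, because the range of $\rho$
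in $t$ does not depend on $s$. We claim:
\begin{equation}\label{eq:cont}
\text{if $I_0$ is a point, then $I_1$ is a point.}
\end{equation}
Indeed, $I_s$ is nondegenerate exactly when it contains a UH cocycle, which is
an open condition on $s$. If $I_s$ is a point, the corresponding cocycle is
unlocked and has $\omega=1$, so it may serve as $A_*$. For $s'>s$ close to
$s$, (M3) places $I_{s'}$ within $C(s'-s)$ of $I_s$. By
Proposition~\ref{prop:cone} every cocycle in $I_{s'}$ is unlocked, so $I_{s'}$
is a point. Thus the set of $s$ for which $I_s$ is a point is closed, and is
open to the right. This proves \eqref{eq:cont}.

\emph{Step 2: normal forms.} Suppose $A=G_0+P\cos2\pi x+P'\sin2\pi x$ is a
counterexample. The identity $\det A=1$ says that $G_0,P,P'$ are pairwise
orthogonal for the quadratic form $\det$, with $\det P=\det P'=d$ and
$\det G_0=1-d$. If $d>0$, scaling $G_0$ to zero deforms $A$, within
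$\mathrm{GL}^+(2,\R)$, to $P\exp(2\pi xP^{-1}P')$. This loop is not
contractible. So $d=-\sinh^2b$ for some $b\geq0$, and
\begin{equation}\label{eq:nf}
A=M\bigl(\cosh b+V\cos2\pi x+V'\sin2\pi x\bigr),
\end{equation}
where $M\in\SL(2,\R)$, the matrices $V,V'$ are traceless,
$Q(V)=Q(V')=\sinh^2b$ and $\langle V,V'\rangle=0$. We may conjugate by
constants in $\SL(2,\R)$ and translate $x$.

\emph{Step 3: the case $b=0$.} Here $V$ and $V'$ are proportional nilpotent
matrices. So we may assume
$A=M\left(\begin{smallmatrix}1&0\\r\cos2\pi x&1\end{smallmatrix}\right)$, with
$rM_{12}=2\tr G\neq0$. A lower triangular conjugation makes $M_{12}=\pm1$ and
$M_{22}=0$. Thus we may assume $A=\pm S_E^{2\lambda\cos2\pi x}$ with
$\lambda\geq1$. The sign does not affect the projective action. By
\eqref{eq:cont}, the label of $E$ is collapsed at every larger coupling. This
contradicts Lemma~\ref{lem:large}.

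\emph{Step 4: the case $b>0$.} We may assume $V=\sinh b\,\sigma_3$ and
$V'=\pm\sinh b\,\sigma_1$, where the sign is the orientation of the pair
$(V,V')$. Write $M=R_{\theta_1}e^{a\sigma_3}R_{\theta_2}$. Conjugating by
$R_{\theta_2}$ and translating $x$ turns $A$ into $A^\pm_{a,b,\theta}$, with
$\sinh a\sinh b\geq1$.

By Lemma~\ref{lem:large}, there are $\lambda>\sinh a\sinh b$ and $E$ such that
$S_E^{2\lambda\cos2\pi x}$ is UH with rotation number $\rho(A)$ modulo one.
This cocycle is the value at $\beta=0$ of
\[
\begin{pmatrix}E&-1\\1&0\end{pmatrix}
\begin{pmatrix}
\sqrt{1+\beta^2}+\beta\sin2\pi x&(2\lambda)^{-1}\beta^2\cos2\pi x\\
2\lambda\cos2\pi x&\sqrt{1+\beta^2}-\beta\sin2\pi x
\end{pmatrix}.
\]
For small $\beta\ne0$ this product is UH with the same rotation number. It has
the form \eqref{eq:nf} with $Q(V)=Q(V')=\beta^2$, and changing the sign of
$\beta$ reverses the orientation. Choose the orientation of $A$. The reduction
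above then gives a UH cocycle $A^\pm_{a',b',\theta'}$ with
$\sinh a'\sinh b'>\sinh a\sinh b$. After adding a multiple of $\pi$ to
$\theta'$, it has the same lifted rotation number as $A$. Join $(a,b)$ to
$(a',b')$ by a segment in the coordinates $(\log\sinh a,\log\sinh b)$. Then
$I_0$ is a point and $I_1$ is not, contrary to \eqref{eq:cont}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cocycle}}
By Propositions~\ref{prop:str} and~\ref{prop:model}, $A$ is not unlocked. By
(M2), $\rho(AR_\theta)$ is constant on a nondegenerate interval containing
$0$. By (M1), $AR_\theta$ is UH in the interior of that interval. \qed

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:amo}}
Let $E$ be as in Theorem~\ref{thm:main}. Since $E$ is in the spectrum, $S_E^v$
is not UH. If $\omega(S_E^v)=0$, then $E$ is subcritical by (P1), and the
conclusion is \cite[Theorem~1.1]{Li}; see also \cite[Theorem~1.1]{Ge}.
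Otherwise the first turning point is $0$, so $\omega=\bar\omega=1$. By
Theorem~\ref{thm:cocycle} and (M2), $S_E^v$ is not unlocked. Applying (M2) to
the Schr\"odinger family, we see that $N_{v,\alpha}$ is constant on a
nondegenerate interval containing $E$. Since $\Sigma_{v,\alpha}$ is the
support of $dN_{v,\alpha}$, the energy $E$ is an endpoint of an open gap.

For the corollary, recall that $L_y=2\pi|y|$ on the spectrum of the critical
almost Mathieu operator \cite{A}. So at height $r/2$ the cocycle is UH and
$L_y$ has slope $2\pi$. This persists under small changes of $(E,v)$,
uniformly over that compact spectrum, and $\Sigma_{v,\alpha}$ lies in its
$\delta$-neighborhood. Hence $\Sigma_{v,\alpha}=\Sigma^1_{v,\alpha}$ for small
$\delta$, and Theorem~\ref{thm:main} applies to every label. \qed

\appendix
\section{Large coupling}
The next lemma is a weak form of the theorem of \cite{AYZ}. Since the coupling
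may depend on the label, standard degenerate perturbation theory suffices.

\begin{lemma}\label{lem:large}
Let $\alpha\in\R\setminus\Q$ and $k\in\Z$. For all sufficiently large
$\lambda$, the operator with potential $2\lambda\cos2\pi x$ has an energy
outside its spectrum at which $N\equiv k\alpha\pmod\Z$.
\end{lemma}
\begin{proof}
For $k=0$, take an energy below the spectrum. Let $m=|k|\geq1$. Dividing by
$\lambda$, we consider the operator $H$ with hopping $\epsilon=1/\lambda$ and
potential $V=2\cos2\pi x$. Choose $E_0\in(-2,2)$ so that the arc $\{V<E_0\}$
has length $k\alpha$ modulo one. Its endpoints can be written as $x_1$ and
$x_1+m\alpha$, and $V'$ has opposite nonzero values at them.

Let $I$ be a small closed interval centered at $x_1$ whose translates
$I+j\alpha$, $0\leq j\leq4m$, are disjoint. Whenever $y=x+n\alpha\in I$, call
$\{n,n+m\}$ a resonant pair. Distinct pairs are more than $3m$ apart. At all
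other sites, $|V-E|\geq C^{-1}$ for $E$ near $E_0$.

Take the Schur complement of $H-E$ onto the resonant sites and expand it in
$\epsilon$. Up to an error of norm $O(\epsilon^{m+1})$, only paths of length at
most $m$ contribute. They give a direct sum, over resonant pairs, of blocks
\[
\begin{pmatrix}a_1(y,E)&\epsilon^mb(y,E)\\\epsilon^mb(y,E)&a_2(y,E)\end{pmatrix},
\qquad b=\prod_{j=1}^{m-1}\bigl(E-V(y+j\alpha)\bigr)^{-1}.
\]
Here $a_1=V(y)-E+O(\epsilon)$ and $a_2=V(y+m\alpha)-E+O(\epsilon)$ in the $C^1$
norm. By the implicit function theorem, $a_1=a_2=0$ at some
$(y_\epsilon,E_\epsilon)$ near $(x_1,E_0)$. At $E=E_\epsilon$ and for all
$y\in I$, we then have $a_1a_2\leq0$ and
$|a_1|\asymp|a_2|\asymp|y-y_\epsilon|$. So the determinant of a block is
negative, and its modulus is comparable to the squared norm of the block. Each
block thus has one eigenvalue of each sign, both of modulus at least
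$\epsilon^m/C$. This dominates the error, so $H-E_\epsilon$ is invertible.

The same expansion holds for the restriction of $H$ to a long interval whose
ends are more than $m$ away from the resonant sites. Inertia is additive under
Schur complements. The restriction of $H-E_\epsilon$ therefore has one negative
eigenvalue for each nonresonant site with $V<E_0$, and one for each resonant
pair. The arc $\{V<E_0\}$ contains exactly half of $I$ and half of
$I+m\alpha$. By unique ergodicity,
\[
N(E_\epsilon)=\bigl(|\{V<E_0\}|-|I|\bigr)+|I|\equiv k\alpha\pmod\Z.\qedhere
\]
\end{proof}

\end{document}
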